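\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\F}{\mathfrak F}
\newcommand{\head}[1]{\medskip{\textbf{\sffamily #1}}}
\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\title{Anti-pluricanonical systems on varieties with nef anti-canonical divisor}
\author{Claude}
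\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove effective non-vanishing for anti-canonical divisors which are nef but not necessarily big: if $X$ is a projective $\epsilon$-lc variety of dimension $d$ with $-K_X$ nef, then $|-mK_X|$ is non-empty for some $m$ depending only on $d$ and $\epsilon$. For smooth $X$ the number $m$ thus depends only on the dimension. We also prove a version for pairs and generalised pairs.
\end{abstract}
\maketitle
\tableofcontents

\section{\bf Introduction}

The ground field is $\C$. Birkar proved that $|-mK_X|\neq\emptyset$ for every klt weak Fano variety $X$, with $m$ depending only on the dimension \cite[Theorem 1.1]{B19}. The same is now known when $K_X\equiv 0$ \cite{O4}\cite{HLS}. These are the two extreme cases of varieties with nef anti-canonical divisor. In between, $-K_X$ need not be semi-ample, complements need not exist, and the vanishing theorems used to lift sections do not apply. This paper treats the whole range.

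\head{Effective non-vanishing.}
Our main result has no bigness assumption.

\begin{thm}\label{t-main}
For each $d\in\N$ and each real $\epsilon>0$ there is $m\in\N$ such that
$$h^0(-mK_X)\neq 0$$
for every projective $\epsilon$-lc variety $X$ of dimension $d$ with $-K_X$ nef.
\end{thm}

\begin{cor}\label{c-main}
Let $X$ be a projective variety with $-K_X$ nef. If $X$ is klt, then $\kappa(-K_X)\ge 0$. If $X$ is canonical, for example smooth, then $h^0(-mK_X)\neq0$ for some $m$ depending only on $\dim X$.
\end{cor}

There is no condition on the Cartier index of $K_X$, and $X$ need not be rationally connected. The existence of some $m$, depending on $X$, was proved for threefolds by Bauer and Peternell \cite{BP} in the smooth case, by Lazi\'c, Matsumura, Peternell, Tsakanikas and Xie \cite{LMPTX} up to numerical equivalence, and by M\"uller \cite{Mu}. In higher dimension, OpenAI \cite{O3} proved it when $-K_X$ has a semi-positive metric with bounded weights and $\chi(\cO_X)\neq 0$. We know of no earlier uniform bound for nef $-K_X$ in arbitrary dimension.

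When $-K_X$ is semi-ample, $m$ can be chosen independently of $\epsilon$; this follows from \cite{B19} and \cite{HLS} (see \ref{l-klt-compl}). We expect the same in general but have not proved it. In this respect Theorem \ref{t-main} falls short of the full analogue of \cite[Theorem 1.1]{B19}.

The other conclusions of \cite[Theorems 1.1 and 1.2]{B19} do not survive the loss of bigness, even on smooth surfaces. On the ruled surface given by the non-split extension of $\cO$ by $\cO$ on an elliptic curve, the only member of $|-mK_X|$ is $2m$ times a section, so there is no complement. On a Halphen surface of index $k$ the system $|-mK_X|$ does not define the anti-canonical fibration for $m<k$.

Nefness cannot be replaced by bigness either. Let $N$ be a general line bundle of degree $2g-1$ on a curve of genus $g\ge2$. Then $X=\PP(\cO\oplus N)$ has $-K_X$ big, but $h^0(-mK_X)=0$ for $0<m<g$.

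\head{Pairs and generalised pairs.}
For a $\Q$-factorial projective variety $X$ let
$$\F(X)=\{D\in N^1(X)\mid D \text{ and } -K_X-\eta D\text{ are pseudo-effective for some }\eta>0\}.$$
Our induction runs over all the divisors in this face of the pseudo-effective cone.

\begin{thm}\label{t-face}
For each $d\in\N$ and each real $\epsilon>0$ there is $m\in\N$ with the following property. Assume that
\begin{itemize}
\item $(X,B+M)$ is a $\Q$-factorial projective generalised $\epsilon$-lc pair of dimension $d$, whose boundary and nef part are $\Q$-divisors,
\item $K_X+B+M\equiv0$, and
\item $D$ is an integral divisor with class in $\F(X)$.
\end{itemize}
Then $mD$ is numerically equivalent to an effective integral divisor. If $X$ is rationally connected, then $h^0(mD)\neq0$.
\end{thm}

\begin{cor}\label{c-pairs}
Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $d$ with $-(K_X+B)$ nef and $pB$ integral, where $p\in\N$. With $m$ as in Theorem \ref{t-face}, the divisor $-mp(K_X+B)$ is numerically equivalent to an effective integral divisor, and it has a non-zero section if $X$ is rationally connected.
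\end{cor}

In particular, the numerical non-vanishing problem of \cite{LMPTX} has a positive answer for klt pairs with rational boundary in every dimension.

\head{Structure of the paper.}
Section 2 lists the results we quote; those in \ref{ss-quoted}(1),(2) come from preprints of 2026. Section 3 constructs fibrations from divisors of high multiplicity. Section 4 contains the inductive step. Section 5 proves non-vanishing without a bound, and Section 6 proves \ref{t-face}. Section 7 gives an equivariant version, from which we deduce \ref{t-main} in Section 8.

\head{Sketch of some proofs.}
Given $D,S\in\F(X)$, we subtract the largest possible multiple of $S$ from $D$. Up to an effective divisor, the remainder comes from $\F(Z)$ where $Z$ is the base of a Fano fibration. This use of pseudo-effective thresholds follows \cite{DHP} and \cite{Go}. The denominators that appear are controlled by \cite{B21} and \cite{B23}.

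To start the induction we need one effective divisor in $\F(X)$. If there is none, we reduce to the case where $L=-K_X$ is nef and study $L+tA$ for $A$ ample and $t\to0$. We show that $\PP(\cO\oplus P)$, with $P$ numerically proportional to $L$, carries divisors of much higher multiplicity than $X$ does. A Wronskian transfers these multiplicities to a $\PP^1$-bundle over $X\times X$. The resulting fibration gives a holomorphic connection on $P$, which is impossible.

The bundle over $X\times X$, and the comparison of its diagonal with its general point, are ideas from the proof of canonical non-vanishing in \cite{O1}, which uses Frobenius. Related jet estimates appear in \cite{Jets}, \cite{LA} and \cite{Xu}. The passage from rationally connected varieties to all varieties through invariant sections follows the strategy of \cite{LMPTX} and \cite{Mu}; our task there is to keep the degree bounded.

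\section{\bf Preliminaries}

\subsection{Conventions}
Divisors have rational coefficients unless stated otherwise. A divisor is \emph{num-effective} if it is numerically equivalent to an effective one. We write $\mu_\Gamma D$ for the coefficient of $\Gamma$ in $D$, and $D=P_\sigma(D)+N_\sigma(D)$ for the decomposition of \cite{Na}. A divisor class is \emph{movable} if it is a limit of positive multiples of classes of linear systems without fixed part. The class $P_\sigma(D)$ is movable.

A \emph{rational fibration} is a dominant rational map with geometrically integral generic fibre. Its fibres are understood to be closed up. Its \emph{conormal sheaf} is the saturated subsheaf $\cC\subseteq\Omega_X$ generically spanned by forms from the base. Sheaves on normal varieties are considered only outside closed subsets of codimension two.

On a fixed projective klt pair, effective $\Q$-Cartier divisors of bounded degree have lc thresholds bounded away from zero. We use this standard fact twice.

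\subsection{Generalised Calabi-Yau pairs}
For generalised pairs see \cite{BZ}. A \emph{generalised Calabi-Yau pair} will mean a $\Q$-factorial projective generalised klt pair $(X,B+M)$, with rational boundary and nef part, such that $K_X+B+M\equiv0$. Changing the nef part by a numerically trivial divisor, we may assume $K_X+B+M\sim_\Q0$.

A birational contraction to a $\Q$-factorial projective variety is crepant for such a pair, so its target is again one. Any finite set of exceptional divisors with generalised log discrepancy at most $1$ can be extracted \cite[Lemma 4.5]{BZ}, and the result is again such a pair.

\subsection{Quoted results}\label{ss-quoted}
(1) A projective generalised lc $\Q$-pair with pseudo-effective adjoint divisor has a minimal model \cite{O2}. The log canonical divisor of a projective lc $\Q$-pair is semi-ample if it is nef \cite{O1} (see also \cite{LA}).

(2) There is $p=p(d)$ with the following properties \cite[Theorems 1.7(i), 1.8(ii), Corollary 1.5(i)]{HLS} (see also \cite{O4}). Let $f\colon X\to T$ be a contraction with $X$ projective klt of dimension at most $d$ and $K_X\sim_\Q0/T$. Then the canonical bundle formula can be written
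$$pK_X\sim pf^*(K_T+B_T+M_T)$$
where $p$ times the moduli b-divisor is b-Cartier. If $T$ is a point, this says $pK_X\sim0$. If $K_X\sim0$, then every automorphism of $X$ acts trivially on $H^0(pK_X)$.

(3) The $\epsilon$-lc Fano varieties of dimension at most $d$ are bounded \cite{B21}. In particular, torsion classes in their class groups have bounded order: such a class defines a quasi-\'etale cover which is again $\epsilon$-lc Fano, and one compares volumes.

(4) Let $(X,B+M)$ be a generalised $\epsilon$-lc Calabi-Yau pair of dimension $d$ and $X\to Z$ a Mori fibre space. The canonical bundle formula gives a generalised Calabi-Yau pair $(Z,B_Z+M_Z)$ \cite{Fi}. It is generalised $\delta$-lc for some $\delta=\delta(d,\epsilon)>0$, by the generalised pair version of \cite[Theorem 1.1]{B23}, proved in the same paper.

(5) Rationally connected varieties $X$ of dimension $d$ which carry a projective generalised $\epsilon$-lc pair with $K_X+B+M\sim_\Q0$ are bounded up to isomorphism in codimension one \cite[Theorem 1.7]{B23}. Hence $\Cl(X)$ has bounded rank and bounded torsion. Indeed, it embeds in $H^2(U,\Z)$ where $U$ is the smooth locus of the bounded model, and these $U$ have finitely many topological types.

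\subsection{Slopes}
Let $Y$ be $\Q$-factorial and projective. A curve class $\gamma$ is \emph{movable} if it is non-negative on effective divisors. Harder-Narasimhan filtrations exist for such $\gamma$, and the maximal slope $\mu_{\gamma,\max}$ is additive under tensor products \cite{GKP1}. The next two lemmas are consequences of the work of Campana and P\u aun. Part (1) of the first is due to Ou \cite{Ou}.

\begin{lem}\label{l-cot}
Let $(Y,B)$ be a $\Q$-factorial projective lc pair of dimension $e$ with $-(K_Y+B)$ nef.
\begin{enumerate}
\item $\mu_{\gamma,\max}(\Omega_Y)\le0$ for every movable curve class $\gamma$.
\item Let $\pi\colon Y'\to Y$ be the blowup of a smooth point $y$ outside $B$, with exceptional divisor $E$. If a non-zero section of $\Omega_Y^{\otimes j}(D)$ on the smooth locus vanishes to order $u$ at $y$, then $\pi^*D-(u-(e-1)j)E$ is pseudo-effective.
\end{enumerate}
\end{lem}
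\begin{proof}
Let $W\to Y'$ be a log resolution and $A$ ample on $W$. Since $-(K_Y+B)$ is nef, for each rational $s>0$ there is a boundary $\Delta$ with simple normal crossing support such that
$$K_W+\Delta\equiv sA+(e-1)E+E_1$$
where $E_1\ge0$ is exceptional over $Y'$. By \cite[Theorem 1.3]{CP}, quotients of the orbifold cotangent bundle of $(W,\Delta)$ have non-negative degree on movable classes. That bundle contains the pullback of $\Omega_W$. So every subsheaf of $\Omega_W$ has degree at most that of $K_W+\Delta$.

Letting $s\to0$ gives $\mu_{\gamma,\max}(\Omega_{Y'})\le(e-1)E\cdot\gamma$ for every movable $\gamma$ on $Y'$. Classes pulled back from $Y$ give (1). In (2), the section embeds $\cO(uE-\pi^*D)$ in $\Omega_{Y'}^{\otimes j}$. Thus $(uE-\pi^*D)\cdot\gamma\le j(e-1)E\cdot\gamma$ for all movable $\gamma$, as required.
\end{proof}

\begin{lem}\label{l-wp}
Let $(W,\Delta)$ be a projective klt pair with $W$ smooth and $K_W+\Delta$ pseudo-effective. Let $\cC$ be the conormal sheaf of a rational fibration on $W$, and $\Delta^h$ the horizontal part of $\Delta$. Then $K_W-c_1(\cC)+\Delta^h$ is pseudo-effective.
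\end{lem}
\begin{proof}
Take a log resolution, and then a smooth model of the base on which every vertical prime divisor of the resolution maps onto a divisor. Apply \cite[Theorem 3.4]{CP} and push forward.
\end{proof}

We also need an estimate of Le Potier-Simpson type.

\begin{lem}\label{l-count}
Let $X$ be $\Q$-factorial projective of dimension $d\ge2$, let $H$ be ample with $\mu_{H^{d-1},\max}(\Omega_X)\le0$, and let $b>0$. Let $\mathcal J$ be a vector bundle on the smooth locus, filtered by bundles $\Sym^j\Omega_X\otimes\cO(D)$ with $D\cdot H^{d-1}\le bmH^d$. Then a space of sections of $\mathcal J$ which generates a subsheaf of rank at most $R$ has dimension at most
$$R\,\big((bm)^dH^d+o(m^d)\big),$$
where the error term is independent of $\mathcal J$ and $R$.
\end{lem}
\begin{proof}
Fix a flag $X\supset X_1\supset\dots\supset X_{d-1}=C\ni x$ cut out by general members of $|lH|$ for a large divisible $l$. By the restriction theorem \cite{Fl}, subsheaves of $\Omega_X|_C$ have non-positive degree. So line subbundles of $\mathcal J|_C$ have degree at most $bml^{d-1}H^d$.

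Successively dividing and restricting a non-zero section along the flag gives orders $(v_1,\dots,v_d)$ and a leading coefficient in the fibre of $\mathcal J$ at $x$. The degree bound gives $v_j\le bm/l$ for $j<d$, and $v_d\le bml^{d-1}H^d$. So at most $(bm)^dH^d+o(m^d)$ order vectors occur. Sections with linearly independent leading coefficients are independent over $\C(X)$. Hence each order vector contributes at most $R$ to the dimension.
\end{proof}

\section{\bf Multiplicities at general points}

Let $H$ be a big divisor on a projective variety $Y$ of dimension $e$, and $y$ a very general point. Put
$$w(H)=\sup\{\mult_yD\mid0\le D\sim_\Q H\}.$$
This is the pseudo-effective threshold of the exceptional divisor $E$ of the blowup $\pi$ at $y$. So it depends only on the numerical class, is invariant under birational pullback, and does not decrease when a pseudo-effective class is added. Moreover,
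\begin{equation}\label{e-conc}
\vol(\pi^*H-\theta w(H)E)\ge(1-\theta)^e\vol(H)\qquad(0\le\theta\le1).
\end{equation}
On a point we set $w=0$ and $\vol=1$.

The first two lemmas are known in various forms; see \cite{EKL}, \cite{HK}, \cite{AI} and \cite[Lemma 3.2]{HLS}. We include proofs of the forms we need.

\begin{lem}\label{l-box}
Let $H$ be nef and big, and let $V\subseteq Y$ be a subvariety of codimension $r$ through a very general point. Let $w_V=\sup\{\mult_VD\mid 0\le D\sim_\Q H\}$. Then $w_V\le w(H)$ and
$$\vol(H)\le\tbinom er\,w_V^{\,r}\vol(H|_V).$$
\end{lem}
\begin{proof}
The first inequality is clear. A resolution $\tilde V$ of $V$ is a fibre of a smooth family dominating $Y$, whose evaluation map is smooth at the generic point of $\tilde V$. Cutting down the parameter space, we may assume that it has dimension $r$ and that the evaluation map is \'etale there. The normal bundle of $\tilde V$ in the family is trivial. Filtering sections by their order along $\tilde V$ gives
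$$h^0(mH)\le\tbinom{\lfloor mw_V\rfloor+r}{r}h^0(\tilde V,mH).$$
Now let $m\to\infty$.
\end{proof}

\begin{lem}\label{l-gap}
Let $H$ be ample, and let $F$ be a very general fibre of a rational fibration on $Y$, with $\dim F>0$. Then there is a finer rational fibration whose very general fibre $V\subset F$ has codimension $r\ge1$ in $F$ and satisfies
$$\vol(H|_F)\ge\big(3^{-e-1}w(H|_F)\big)^r\vol(H|_V).$$
It is equivariant under any group preserving $H$ and the given fibration.
\end{lem}
\begin{proof}
Work over the function field $k$ of the base, so that $F=Y$, and put $w=w(H)$. For a $k$-generic point $x$ and $0<a<w$, let $B_x(a)$ be the intersection of the supports of all $0\le D\sim_\Q H$ with $\mult_xD>a$. This proper closed subset contains $x$, is defined over $k(x)$, and grows with $a$. So for some $a\in\{3^{-2}w,\dots,3^{-e-1}w\}$, the sets $B_x(a)$ and $B_x(3a)$ have the same dimension at $x$. Take the largest such $a$. Let $V$ be a component of $B_x(a)$ through $x$ of this dimension. It is also a component of $B_x(3a)$.

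Let $s\in H^0(mH)\otimes k(x)$ have order greater than $3am$ at $x$. Applying at most $2am$ derivations of $k(x)/k$ to $s$ leaves order greater than $am$, so the result vanishes on $V$. By the differentiation lemma \cite[\S2]{EKL}, $\mult_Vs>2am$. For suitable $m$ such sections cut out $B_x(3a)$. Intersect $r$ general ones, discarding at each step the components not containing $V$. As $H$ is ample, we get $\vol(H)\ge(2a)^r\vol(H|_V)$.

Let $y$ be a generic point of $V$. The multiplicity estimate gives $B_y(a)\subseteq B_x(3a)$, and the latter equals $V$ near $y$. Since $y$ is also $k$-generic, $B_y(a)$ has dimension $\dim V$ at $y$. So $V$ is its only component through $y$. Thus every generic point $x$ lies on a unique component $V_x$ of $B_x(a)$, and $V_y=V_x$ for generic $y\in V_x$. The map $x\mapsto[V_x]$ to the Chow variety is the required fibration. It is equivariant because its construction involves no choices.
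\end{proof}

For sequences of non-negative numbers, $a\lesssim b$ means $a\le Cb$ with $C$ constant along the sequence. We write $a\approx b$ if also $b\lesssim a$.

\begin{prop}\label{p-tight}
Let $Y$ be $\Q$-factorial projective of dimension $e\ge1$, let $H$ run through a sequence of ample divisors, and put $w=w(H)$. After passing to a subsequence, for each $H$ there is a rational fibration whose very general fibre $V$ has a fixed codimension $r\ge1$ and satisfies
\begin{enumerate}
\item $w^r\vol(H|_V)\lesssim\vol(H)$, and
\item $w(H|_V)=o(w)$.
\end{enumerate}
If $\Gm$ acts on $Y$ preserving each $H$, the fibrations can be chosen equivariant.

Assume in addition that $\beta$ is a movable curve class, integral on integral divisors, with $\mu_{\beta,\max}(\Omega_Y)\le0$ and $H\cdot\beta=o(w)$. Then the conormal sheaves $\cC$ eventually satisfy
\begin{enumerate}
\item[(3)] $c_1(\cC)\cdot\beta=0$.
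\end{enumerate}
\end{prop}
\begin{proof}
The fibrations come from an extremal choice. For (3), we filter the trivial bundle of sections of $mH$ by leading terms. If $\cC$ had negative degree, this trivial bundle would have negative degree too.

\step1 We choose the fibrations. The constant map satisfies (1) with $r=0$. Among all subsequences and all (equivariant) fibrations satisfying (1), choose $r$ maximal. If (2) failed, then $w(H|_V)\gtrsim w$ along a subsequence, and Lemma \ref{l-gap} would increase $r$. So (2) holds, and hence $r\ge1$.

\step2 We set up the filtration. Suppose $\kappa:=-c_1(\cC)\cdot\beta\neq0$ along a subsequence. Then $\kappa\ge1$. Let $\mathcal Q=\cC/\cC'$ be the last Harder-Narasimhan quotient of $\cC$, and let $\mathcal S=\Omega_Y/\cC$. Since subsheaves of $\Omega_Y$ have non-positive degree,
$$\mu_{\beta,\max}(\cC')\le0,\qquad\mu_{\beta,\max}(\mathcal Q)\le-\kappa/r,\qquad\mu_{\beta,\max}(\mathcal S)\le\kappa.$$

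Let $U$ be the part of the smooth locus where these sheaves are locally free. Its complement has codimension at least two. At $u\in U$ choose formal coordinates $(y',y'',z)$ such that $y=(y',y'')$ is constant on the leaves of the foliation, $dy$ spans $\cC$, and $dy'$ spans $\cC'$ at $u$.

Expand a section of $mH$ in these coordinates. Keep the terms of lowest degree $i$ in $y$, among them those of highest degree $l$ in $y''$, and among those the terms of lowest degree $j$ in $z$. The result is a well-defined element of the fibre at $u$ of
$$\Sym^{i-l}\cC'\otimes\Sym^l\mathcal Q\otimes\Sym^j\mathcal S\otimes\cO(mH).$$
Order the triples $(i,-l,j)$ lexicographically. The resulting filtration at the generic point extends to a filtration of $H^0(mH)\otimes\cO_U$ by saturated subsheaves. Taylor coefficients vanishing generically vanish on all of $U$, so each graded piece embeds in the corresponding bundle above. If $n_{ilj}$ is its rank, taking degrees gives
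\begin{equation}\label{e-deg}
0\le\sum n_{ilj}\,(mH\cdot\beta-l\kappa/r+j\kappa).
\end{equation}

\step3 We estimate the sum. Take $u$ very general, on the fibre $V$. The coefficients of the part of degree $i$ in $y$ are sections of $mH$ on a resolution $\tilde V$. Thus $i\le mw$ and $j\le m\,w(H|_V)$ whenever $n_{ilj}\ne0$. For the same reason, for $\theta>0$,
$$\sum_{l\le\theta mw}n_{ilj}\le(\theta mw+1)(mw+1)^{r-1}h^0(\tilde V,mH).$$
By (1) we can fix $\theta$, independently of $H$, so that the right side is at most $\frac12h^0(mH)$ for large divisible $m$. Now \eqref{e-deg} gives
$$\kappa\Big(\frac{\theta w}{2r}-w(H|_V)\Big)\le H\cdot\beta.$$
This contradicts (2), $\kappa\ge1$ and $H\cdot\beta=o(w)$.
\end{proof}

\section{\bf Descent to the base of a Fano fibration}

Suppose a rational fibration $g\colon X\dashrightarrow Z$ of $\Q$-factorial projective varieties maps each vertical prime divisor $\Gamma$ onto a prime divisor $Q$, with multiplicity $m_\Gamma$. We then put $g^*Q=\sum_{\Gamma\mapsto Q}m_\Gamma\Gamma$. If $p\colon W\to X$ and $h\colon W\to Z$ resolve $g$, then $g^*=p_*h^*$. So $g^*$ preserves integrality, effectivity, and linear and numerical equivalence.

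\begin{prop}\label{p-descent}
Given $d$ and $\epsilon$, there are $q\in\N$ and $\delta>0$ with the following property. Let $(X,B+M)$ be a generalised $\epsilon$-lc Calabi-Yau pair of dimension $d$. Let $D,S\in\F(X)$ be $\Q$-divisors with $S\not\equiv0$, and let $\tau\ge0$ be the largest number such that $D-\tau S$ is pseudo-effective. Then $\tau$ is rational and
$$D-\tau S\sim_\Q g^*G+R$$
where
\begin{itemize}
\item $g\colon X\dashrightarrow Z$ is as above, with $\dim Z<d$,
\item $Z$ carries a generalised $\delta$-lc Calabi-Yau pair, and
\item $G\in\F(Z)$ and $R\ge0$ are $\Q$-divisors.
\end{itemize}
If $D$ and $S$ are integral and $-K_X-\frac12S$ is pseudo-effective, then we can arrange that $q\tau$, $qG$, $qR$ are integral and $q(D-\tau S)\sim q(g^*G+R)$.
\end{prop}
\begin{proof}
We find a Mori fibre space on whose fibres $D-\tau S$ is trivial, modify its base, and use weak positivity to place $G$ in $\F(Z)$. Write $D_s=D-sS$.

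\step1 We construct the Mori fibre space. Let $s>\tau$ be rational. Choose a rational $\eta>0$ with $-K_X+\eta D_s$ pseudo-effective, and an ample $A$ with $\eta D_s+A$ not pseudo-effective. The class $-K_X+\eta D_s+A$ is big. So for small $\lambda>0$ there is a klt pair $(X,\Delta)$ with
$$\Delta\equiv(1-\lambda)(B+M)+\lambda(-K_X+\eta D_s+A).$$
Then $K_X+\Delta\equiv\lambda(\eta D_s+A)$, and an MMP on it ends with a Mori fibre space $X'\to Z_0$ \cite{BCHM}. We denote pushdowns to $X'$ by primes.

The map $X\dashrightarrow X'$ is crepant for $K_X+B+M$, so the general fibres are $\epsilon$-lc Fano varieties. By \ref{ss-quoted}(3) there is a curve $C$ in a general fibre, lying in the smooth locus and moving in a covering family, with $0<-K_{X'}\cdot C\le b$ where $b=b(d,\epsilon)$. We have $D'_s\cdot C<0\le D'_\tau\cdot C$, hence
$$S'\cdot C>0\quad\text{and}\quad\tau\le\frac{D'\cdot C}{S'\cdot C}<s.$$
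Since $D,S\in\F(X)$, both intersection numbers are bounded independently of $s$, and so are their denominators. The ratio therefore takes finitely many values. For $s$ close to $\tau$ it equals $\tau$. Thus $\tau\in\Q$ and $D'_\tau\equiv0/Z_0$.

By \ref{ss-quoted}(3), some integral multiple $q_1D'_\tau$ is linearly trivial on the generic fibre. So $q_1D_\tau\sim q_1R_0$ where every horizontal component of $R_0$ is contracted on $X'$. Under the last hypothesis of the proposition, $S'\cdot C$ is an integer at most $2b$. In that case we can choose $q_1$, with $q_1\tau\in\Z$, depending only on $d,\epsilon$.

\step2 We define $Z$, $G$ and $R$. By \ref{ss-quoted}(4), $Z_0$ carries a generalised $\delta$-lc Calabi-Yau pair. A vertical prime divisor $\Gamma$ on $X$ restricts on $\C(Z_0)$ to a valuation $m_\Gamma\operatorname{ord}_Q$. By the definition of the discriminant,
$$\delta\le a(Q,Z_0,B_{Z_0}+M_{Z_0})\le\frac{a(\Gamma,X,B+M)}{m_\Gamma}\le\frac1{m_\Gamma}.$$
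Only finitely many of these $Q$ are exceptional over $Z_0$. Let $Z\to Z_0$ extract exactly those. Then $g^*$ is defined, $m_\Gamma\le1/\delta$, and every prime divisor of $Z$ is dominated by a prime divisor of $X$. Put
$$G=\sum_Q\Big(\min_{\Gamma\mapsto Q}\frac{\mu_\Gamma R_0}{m_\Gamma}\Big)Q,\qquad R=R_0-g^*G.$$
The vertical part of $R$ is effective, and over each $Q$ there is a $\Gamma$ with $\mu_\Gamma R=0$. The integrality claims hold with $q=q_1\lfloor1/\delta\rfloor!$.

\step3 We show that $R\ge0$ and that $G$ is pseudo-effective. Let $p\colon W\to X$ be a high log resolution, mapping to $X'$ and, by $h$, to $Z$. Write $p^*R_0=h^*G+R_W$ and put $T=R_W-N_\sigma(p^*R_0)$. Then $h^*G+T$ is movable.

On a very general fibre of $h$, the divisor $T$ is movable and its positive part is exceptional over $X'$. By the negativity lemma \cite[Lemma 3.3]{B12} it is non-positive there. Being pseudo-effective, it is then zero there. So $T$ is vertical, and the horizontal part of $R_W$ equals that of $N_\sigma(p^*R_0)$. This proves $R\ge0$.

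The positive part of $T$ misses a divisor over each prime divisor of $Z$, that is, it is very exceptional over $Z$. The same lemma gives $T\le0$. Hence $h^*G$, and therefore $G$, is pseudo-effective.

The same argument with $R=0$ shows that any divisor $G_1$ on $Z$ with $g^*G_1$ pseudo-effective is itself pseudo-effective.

\step4 We show $G\in\F(Z)$. For some $\eta>0$ the divisor $-K_X-\eta g^*G$ is pseudo-effective. Hence so is $-p^*K_X-\eta h^*G+E_0$ for some $p$-exceptional $E_0\ge0$. Fix an ample $A$ on $W$. For rational $s\in(0,1]$ choose
$$0\le\Theta_s\equiv-p^*K_X-\eta h^*G+E_0+sA.$$
Write $K_W+B_W+M_W=p^*(K_X+B+M)$ and $K_W+C_W=p^*K_X$. Then $C_W\le B_W$. The $\Theta_s$ have bounded degree, so there is $\lambda\in(0,1)$, independent of $s$, for which
$$\Delta_s=\big((1-\lambda)B_W+\lambda C_W\big)^{\ge0}+\lambda\Theta_s+A_s$$
is a klt boundary. Here $A_s\equiv(1-\lambda)M_W+sA$ is general. We get
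$$K_W+\Delta_s\equiv E_1-\lambda\eta h^*G+(1+\lambda)sA$$
with $E_1\ge0$ exceptional over $X$.

Adding to $\Delta_s$ the pullback of a general sufficiently ample divisor on $Z$ makes this class pseudo-effective, without changing the horizontal part. So $K_W-c_1(\cC)+\Delta_s$ is pseudo-effective by Lemma \ref{l-wp}. On $X$ we have $c_1(\cC)\sim g^*K_Z+\sum(m_\Gamma-1)\Gamma$. Pushing down and letting $s\to0$, we find that $g^*(-K_Z-\lambda\eta G)$ is pseudo-effective. By Step 3, so is $-K_Z-\lambda\eta G$.
\end{proof}

\section{\bf Non-vanishing}

The next proposition excludes the case in which descent gives nothing.

\begin{prop}\label{p-core}
Let $X$ be $\Q$-factorial projective klt of dimension $d$. Assume $L=-lK_X$ is Cartier and nef, where $l\in\N$, with numerical dimension $0<\nu<d$. Let $A$ be an ample Cartier divisor and put $\alpha=L^\nu A^{d-\nu-1}$. Then the following cannot both hold:
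\begin{enumerate}
\item[(a)] $\Gamma\cdot\alpha>0$ for every prime divisor $\Gamma$;
\item[(b)] every pseudo-effective $\Q$-divisor $N$ with $N\cdot\alpha=0$ is numerically a multiple of $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume both hold. Steps 1--4 find a multiple $P$ of $L$ whose $\PP^1$-bundle carries large multiplicities. Steps 5 and 6 transfer them to a bundle over $X\times X$. Steps 7 and 8 produce a connection on $P$.

Let $t$ run through positive rational numbers tending to $0$; we pass to subsequences freely. Put
$$H=L+tA,\qquad v=\vol(H)\approx t^{d-\nu},\qquad w=w(H).$$
Since $w^d\ge v\gtrsim t^{d-1}$, we have $t=o(w)$. Also $H\cdot\alpha=tA\cdot\alpha$. By Lemma \ref{l-cot}(1) and Proposition \ref{p-tight}, there are fibrations with fibres $V$ of codimension $r\ge1$ and conormal sheaves $\cC$ such that
\begin{equation}\label{e-tight}
w^r\vol(H|_V)\lesssim v,\qquad c_1(\cC)\cdot\alpha=0.
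\end{equation}

\step1 We show $w\to0$. Otherwise $\vol(H|_V)\lesssim t^{d-\nu}$ along a subsequence. For each $V$, the function $s\mapsto\vol((L+sA)|_V)$ is a polynomial with non-negative integer coefficients. So, fixing one small $t$ and its $V$, this polynomial is $O(s^{d-\nu})$ as $s\to0$.

Resolve this fibration by $p\colon W\to X$, and let $\Gamma$ be the pullback to $W$ of a general very ample divisor on the base. Lemma \ref{l-box} gives
$$s^{d-\nu-1}\,p_*\Gamma\cdot\alpha\le\vol(\Gamma+p^*L+sp^*A)=O(s^{d-\nu}).$$
Thus $p_*\Gamma\cdot\alpha=0$, contradicting (a).

\step2 We show that $N=-c_1(\cC)$ can be taken independent of $t$. The sheaf $\Omega_X$ is $\alpha$-semistable of degree zero. Fix a maximal chain of saturated subsheaves of degree zero. The graded pieces of the induced filtration on $\cC$ have non-positive degrees adding up to zero, so all have degree zero. By maximality, each is zero or has full rank in the corresponding graded piece of $\Omega_X$. In the latter case the two agree in codimension one, by (a). So only finitely many linear equivalence classes $N$ occur, and we fix one.

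By Lemma \ref{l-cot}(1), $N$ is pseudo-effective. By (b), $N\equiv c_0L$ for some $c_0\ge0$.

\step3 We show $c_0>0$. If $V$ is a point, then $N\sim-K_X$. Assume $\dim V>0$ and $N\equiv0$. By \eqref{e-tight} and Lemma \ref{l-box} there is $0\le D\sim_\Q H$ with $\mult_VD\gtrsim w$. The degree of $D$ is bounded. So for a small fixed $\eta>0$ and a general $D'\equiv(\frac1l-\eta)H$, the pair $(X,\Delta=\eta D+D')$ is klt, and $K_X+\Delta\equiv\frac tlA$.

Let $E$ be the divisor obtained by blowing up the generic point of $V$. Take a log resolution $p\colon W\to X$ on which $E$ appears, and let $\Delta_W$ be the positive part of the crepant boundary. By Lemma \ref{l-wp},
$$\Xi=K_W-c_1(\cC_W)+\Delta_W^h$$
is pseudo-effective. Represent $K_W-c_1(\cC_W)$ and $K_X+N$ by the same rational relative form of top degree. The fibration is smooth at the generic point of $V$, and $E$ is vertical. Therefore
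$$p_*\Xi\le K_X+N+\Delta,\qquad\mu_E\Xi=\mu_E\,p^*(K_X+N+\Delta)-\mult_V\Delta.$$
Push forward sections of small ample perturbations of $\Xi$. They give divisors with multiplicity nearly $\mult_V\Delta$ along $V$, in classes tending to $K_X+N+\Delta\equiv\frac tlA$. Hence $w\lesssim\mult_V\Delta\le w(\frac tlA)\lesssim t$, a contradiction.

Fix a Cartier multiple $P$ of $N$. Then $P\equiv cL$ with $c>0$.

\step4 We compare $X$ with $\hat X=\PP(\cO\oplus\cO(P))$. First we claim that $P$ has a non-zero section on a resolution $\tilde V$ of $V$. Let $\phi$ be the pullback of a non-zero rational $r$-form on the base of the fibration. Then $N\sim-\Div\phi$ on $X$. By generic smoothness, $\phi$ has order zero along every horizontal divisor, on any smooth variety generically finite over $X$.

On a local index one cover write $\Div\phi=\Div f$. The reflexive form $\phi/f$ is regular on a resolution \cite[Theorem 1.4]{GKKP}. So $f$ has non-positive order along horizontal divisors. Thus the pullback of $-\Div\phi$ to a resolution of the fibration has effective horizontal part. Restricting to $\tilde V$ proves the claim.

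Let $\xi$ be the tautological class on $\hat X$, which is nef, and put
$$\hat H=\xi+H,\qquad\sigma=w(\hat H).$$
Since $\xi^2=\xi P$ and $cH-P$ is nef, $\vol(\hat H)\approx v$. A section of $P$ on $\tilde V$ defines a lift $\tilde V\to\hat X$ which pulls $\xi$ back to $P$. After scaling the section, the lift passes through a very general point. Lemma \ref{l-box} and \eqref{e-tight} give
$$v\lesssim\sigma^{r+1}\vol((H+P)|_V)\lesssim\sigma^{r+1}v/w^r.$$
So $\sigma^{r+1}\gtrsim w^r$. By Step 1,
\begin{equation}\label{e-sigma}
w=o(\sigma).
\end{equation}

\step5 We find many sections vanishing along a diagonal. Subscripts $1,2$ denote pullback from the factors of $X\times X$. Let
$$Y=\PP(\cO(P_1)\oplus\cO(P_2)),\qquad\tilde H=\zeta+H_1+H_2$$
where $\zeta$ is tautological. Each of the projections $p_1,p_2\colon Y\to X$ has polarised fibres $(\hat X,\hat H)$. For divisible $m$,
\begin{equation}\label{e-weights}
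H^0(m\tilde H)=\bigoplus_{j=0}^mH^0(mH+jP)\otimes H^0(mH+(m-j)P),
\end{equation}
and so $\vol(\tilde H)\approx v^2$.

Let $\Sigma\subset Y$ be the section over the diagonal given by the sum map $\cO(P)^{\oplus2}\to\cO(P)$. Then $\tilde H|_\Sigma=2H+P$. Over the smooth locus $X^\circ$ of $X$, the conormal bundle of $\Sigma$ is an extension of $\cO$ by $\Omega_X$.

Fix $\theta\in(0,1)$ and put $i=\lfloor\theta\sigma m\rfloor$. On $X^\circ$ consider the map
$$p_{2*}\cO(m\tilde H)\to\mathcal J:=p_{2*}\big(\cO(m\tilde H)\otimes\cO_Y/I_\Sigma^i\big).$$
On a very general fibre it evaluates sections of $m\hat H$ on jets of order less than $i$ at a very general point of $\hat X$. By \eqref{e-conc} its rank is at most $((d+1)\theta+o(1))h^0(m\hat H)$ as $m\to\infty$.

By Lemma \ref{l-count}, the image of $H^0(m\tilde H)$ in $H^0(X^\circ,\mathcal J)$ has dimension at most $C\theta v^2m^{2d+1}$ for large $m$, with $C$ independent of $t$ and $\theta$. So we can fix $\theta$, independently of $t$, such that for large divisible $m$ the sections of order at least $i$ along $\Sigma$ form a subspace of dimension at least $n/2$, where $n=h^0(m\tilde H)$.

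\step6 We show
\begin{equation}\label{e-wY}
w(\tilde H)\gtrsim\sigma.
\end{equation}
Let $Y^\circ\to X^\circ\times X^\circ$ be the $\Gm$-torsor obtained by removing the two coordinate sections. Let $i_1,\dots,i_n$ be the orders at a very general point of a basis of $H^0(m\tilde H)$ adapted to the order filtration there. Put $k=\sum i_a$, so that $k\le nm\,w(\tilde H)$.

For a basis $s_1,\dots,s_n$, consider the local determinants $\det(\partial^{I_a}s_b)$. Up to a constant factor they do not depend on the basis. At any point, such a determinant has order at least $\sum_b\operatorname{ord}s_b-\sum_a|I_a|$. In particular, it vanishes identically when $\sum|I_a|<k$. Hence those with $|I_a|=i_a$ for all $a$ transform as the components of a tensor
$$\omega\in H^0\big(Y^\circ,\Omega_Y^{\otimes k}(nm\tilde H)\big).$$
Evaluating on the adapted basis at the very general point shows $\omega\neq0$. By Step 5, $\omega$ has order at least $ni/2-k$ at each point of $\Sigma\cap Y^\circ$.

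Choose the basis homogeneous for \eqref{e-weights}, with weights $j_b$, and put $J=\sum j_b\le nm$. Then $\omega$ is an eigenvector of $\Gm$. So it descends to a non-zero section of
$$\mathcal E^{\otimes k}\otimes\big(\cO(nmH+JP)\boxtimes\cO(nmH+(nm-J)P)\big)$$
on $X^\circ\times X^\circ$, where $\mathcal E$ is the bundle of invariant $1$-forms of $Y^\circ$. On a slice $X^\circ\times\{y\}$ we have
\begin{equation}\label{e-atiyah}
\mathcal E=\mathcal A\oplus\cO^{d},\qquad0\to\Omega_X\to\mathcal A\to\cO\to0,
\end{equation}
where $\cO^d$ is the restriction of $p_2^*\Omega_X$, and $\mathcal A$ is the Atiyah extension of $P$.

Take $y$ very general and restrict to the slice. The first non-zero graded component of our section is a section of $\Omega_X^{\otimes j}(nmH+JP)$ with $j\le k$. It has order at least $ni/2-k$ at $y$. Lemma \ref{l-cot}(2) gives
$$ni/2-dk\le w(nmH+JP)\le nm(1+c)w.$$
Divide by $nm$ and let $m\to\infty$. We get $\theta\sigma/2\le d\,w(\tilde H)+(1+c)w$. With \eqref{e-sigma}, this proves \eqref{e-wY}.

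\step7 We apply Proposition \ref{p-tight} to $(Y,\tilde H)$. Let $\beta$ be the class $\xi^{\nu+1}A^{d-\nu-1}$ on a very general fibre of $p_2$. It is movable and integral on integral divisors. It has degree zero on $\xi$, on $L_1$ and on the two coordinate sections, and it projects to $c^\nu\alpha$ on the slice. In particular, $\tilde H\cdot\beta=O(t)=o(w(\tilde H))$.

The variety $Y$ is $\Q$-factorial \cite{BGS}. Lemma \ref{l-cot}(1) applies to it, with the two coordinate sections as boundary. So we get equivariant fibrations, with fibres $U$ of codimension $\rho\ge1$ and conormal sheaves $\cC_Y$, such that
\begin{equation}\label{e-U}
\vol(\tilde H|_U)\lesssim v^2/\sigma^\rho,\qquad c_1(\cC_Y)\cdot\beta=0.
\end{equation}

We claim that $U$ dominates both factors and is not a union of orbits. Let $U_2=p_2(U)$ have codimension $r_2$. Let $U_y\subseteq\hat X$ be a component of the fibre of $U\to U_2$ through a very general point; it has codimension $\rho-r_2$. As $\tilde H-H_2$ is nef, Lemma \ref{l-box} gives
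$$\vol(\tilde H|_U)\ge\vol(H|_{U_2})\vol(\hat H|_{U_y})\gtrsim\frac v{w^{r_2}}\cdot\frac v{\sigma^{\rho-r_2}}.$$
By \eqref{e-sigma} and \eqref{e-U}, $r_2=0$ for small $t$. The same holds for $p_1$.

If $U$ were a union of orbits, then $U_y$ would be the preimage of a subvariety $U'\subset X$ of codimension $\rho$. Then $\vol(\tilde H|_U)\ge v\vol(H|_{U'})\gtrsim v^2/w^\rho$. This is again impossible for small $t$.

\step8 We reach a contradiction. Fix a small $t$. The sheaf $\cC_Y$ descends to a subsheaf of $\mathcal E$. Let $\mathcal G$ be its restriction to a very general slice. By \eqref{e-U}, $\mathcal G$ has $\alpha$-degree zero. In terms of \eqref{e-atiyah}, Step 7 says that $\mathcal G\cap\Omega_X=0$ and that the composite $\mathcal G\to\mathcal A\to\cO$ is non-zero.

So $\mathcal G$ embeds in $\mathcal E/\Omega_X=\cO^{d+1}$, and hence in $\cO^\rho$ with torsion cokernel. The determinant of this embedding vanishes on a divisor of $\alpha$-degree zero. By (a), $\mathcal G\simeq\cO^\rho$ outside codimension two.

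Some section of $\mathcal A$ on this open set therefore maps to a non-zero regular function, which must be constant. So the Atiyah extension splits there, and $P$ has degree zero on a general complete intersection curve. This contradicts $P\equiv cL$ with $c>0$ and $\nu>0$.
\end{proof}

\begin{prop}\label{p-nonvan}
If $(X,B+M)$ is a generalised Calabi-Yau pair, then every $\Q$-divisor in $\F(X)$ is num-effective.
\end{prop}
\begin{proof}
We use induction on $d=\dim X$, and show that a minimal counterexample satisfies (a) and (b) of Proposition \ref{p-core}.

\step1 We reduce to the case where $-K_X$ is nef. By Proposition \ref{p-descent} and induction, $D-\tau S$ is num-effective whenever $D,S,\tau$ are as in that proposition. If $K_X\equiv0$, then $\F(X)=0$. Otherwise we can take $S=-K_X$, so it is enough to show that $-K_X$ is num-effective.

Suppose it is not, and choose such an $X$ of least Picard number. Taking $D=-K_X$, we see in turn that
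\begin{enumerate}
\item[(i)] $\F(X)$ contains no non-zero effective divisor, and
\item[(ii)] every $\Q$-divisor in $\F(X)$ is numerically a multiple of $-K_X$.
\end{enumerate}
In particular, $B=0$. For small rational $u>0$, the pair $(X,(1+u)M)$ is generalised klt with adjoint class $-uK_X$. By \ref{ss-quoted}(1) it has a $\Q$-factorial minimal model, which is a birational contraction of $X$ as the pair is generalised klt. This model is again a counterexample.

So we may assume that $L=-lK_X$ is nef and Cartier. It is neither big nor numerically trivial. Define $\nu$, $A$, $\alpha$ and $H=L+tA$ as in Proposition \ref{p-core} and its proof.

\step2 We show that a movable class $\Xi$ with $\Xi\cdot\alpha=0$ lies in $\F(X)$. Expanding in $t$ gives $H^{d-1}\cdot\Xi\lesssim t^{d-\nu}\approx H^d$. Siu's inequality \cite[Theorem 2.2.15]{La} shows that $H-\eta\Xi$ is pseudo-effective whenever $d\eta H^{d-1}\cdot\Xi<H^d$. It applies because $\Xi$ is a limit of pushdowns of nef classes on birational models. We can take $\eta>0$ independent of $t$. Letting $t\to0$, we see that $L-\eta\Xi$ is pseudo-effective.

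\step3 We verify (a) and (b). Suppose $\Gamma$ is prime with $\Gamma\cdot\alpha=0$. For $s>0$ we have $P_\sigma(\Gamma+sL)=a\Gamma+sL$ for some $a\ge0$. This class lies in $\F(X)$ by Step 2, so $a=0$ by (i).

Take $s>2d$, then a small $u>0$, then a general ample $A'$ small enough that $(X,u\Gamma+A')$ is klt and $\Gamma$ is a component of $N_\sigma(K_X+u\Gamma+A'+sL)$. An MMP on this big divisor terminates \cite{BCHM} and contracts $\Gamma$. It is $L$-trivial by the bound on lengths of extremal rays. It therefore gives a counterexample of smaller Picard number, which is impossible. This proves (a).

If $N$ is pseudo-effective with $N\cdot\alpha=0$, then $N_\sigma(N)=0$ by (a). So $N\in\F(X)$ by Step 2, and (ii) gives (b). This contradicts Proposition \ref{p-core}.
\end{proof}

\section{\bf Proof of Theorem \ref{t-face}}

We first record the case where a klt $\Q$-complement exists. The argument is that of \cite[\S6]{B19}, with \ref{ss-quoted}(2) replacing the assumption that the fibres are of Fano type.

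\begin{lem}\label{l-klt-compl}
There is $n=n(d)$ such that $h^0(-nK_X)\neq0$ whenever $(X,\Delta)$ is a projective klt pair of dimension $d$ with $K_X+\Delta\equiv0$.
\end{lem}
\begin{proof}
We may assume $X$ is $\Q$-factorial. By \ref{ss-quoted}(1), $K_X+\Delta\sim_\Q0$, and $(X,(1+u)\Delta)$ has a good minimal model for small $u>0$. Passing to it does not change the spaces $H^0(-nK_X)$. So we may assume that $-K_X$ is semi-ample, defining $f\colon X\to T$.

Apply \ref{ss-quoted}(2). If $T$ is a point we are done. Otherwise $(T,B_T+M_T)$ is generalised klt with anti-ample adjoint divisor, so $T$ is of Fano type. Let $1-a$ be the coefficient in $B_T$ of a prime divisor $Q$, and let $k$ be the multiplicity in $f^*Q$ of a divisor dominating $Q$. Then $0<a\le1/k$. Also $pka\in\Z$, because $pK_X$ and $pM_T$ are integral. So $1-a=1-\frac{i/p}{k}$ with $1\le i\le p$.

Thus the coefficients of $B_T$ lie in a fixed hyperstandard set. By boundedness of complements for generalised pairs of Fano type \cite[Theorem 1.10]{B19}, $-n(K_T+B_T+M_T)$ is linearly equivalent to an effective divisor, for some multiple $n$ of $p$ depending only on $d$. Pull it back to $X$.
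\end{proof}

\begin{proof}[Proof of Theorem \ref{t-face}]
We prove the numerical statement by induction on $d$; it is trivial for $d=0$. We may assume $\epsilon<\frac12$. Let $q,\delta$ be as in Proposition \ref{p-descent}, and let $m'$ be valid for $\delta$ in all dimensions less than $d$. If $D,S$ satisfy the last hypothesis of that proposition, then $q\tau\in\Z$ and
\begin{equation}\label{e-ind}
m'q(D-\tau S)\text{ is numerically equivalent to an effective integral divisor.}
\end{equation}

First take $D=-K_X$. By Proposition \ref{p-nonvan} there is $0\le\Delta\equiv-K_X$. If $(X,\Delta)$ is klt, apply Lemma \ref{l-klt-compl}. Otherwise there is a rational $\lambda\in[0,1)$ for which the least log discrepancy of
$$\big(X,(1-\lambda)B+\lambda\Delta+(1-\lambda)M\big)$$
lies in $[\epsilon,\frac12]$. Let $S$ be a prime divisor attaining it. Let $X_1\to X$ extract $S$, with $X_1=X$ if $S$ lies on $X$.

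Then $X_1$ carries a generalised $\epsilon$-lc Calabi-Yau pair whose boundary contains $\frac12S$. Apply \eqref{e-ind} to $-K_{X_1}$ and $S$, add back $m'q\tau S$, and push down. In both cases $-nm'qK_X$ is numerically equivalent to an effective integral divisor.

Now let $D$ be arbitrary. If $K_X\equiv0$, then $D\equiv0$. Otherwise apply \eqref{e-ind} with $S=-K_X$. Together with the previous case, it shows that $m=nm'q^2$ works.

Finally, if $X$ is rationally connected, numerically trivial integral divisors are torsion. Their order is bounded by \ref{ss-quoted}(5). So a bounded multiple of $m$ gives linear equivalence.
\end{proof}

\section{\bf Invariant sections}

\begin{prop}\label{p-inv}
Given $d$ and $\epsilon$, there is $m\in\N$ with the following property. Let $F$ be a rationally connected projective $\epsilon$-lc variety of dimension at most $d$ with $-K_F$ nef. Let $G$ be a linear algebraic group acting on $F$ whose identity component is central. Then $H^0(-mK_F)^G\neq0$.
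\end{prop}
\begin{proof}
We reduce to a torus acting with bounded weights. Its invariant sections are then the sections of one divisor on a larger variety, to which Theorem \ref{t-face} applies. We may assume the action is faithful. Taking products of translates, we may also replace $G$ by subgroups of bounded index.

\step1 We reduce to a torus. By \ref{ss-quoted}(5), $F$ is isomorphic in codimension one to a normal variety $F_0$, embedded with bounded degree by a complete linear system $|H_0|$. Moreover, $\Cl(F)$ has bounded rank and torsion. The group $G$ acts on $\Cl(F)$ through a finite group, whose order is bounded by Minkowski's theorem. So we may assume $G\subseteq\Aut(F_0,H_0)$.

The latter group is the stabiliser of a point in a Hilbert scheme of finite type, so it has a bounded number of components. We may thus assume that $G$ lies in its identity component $\mathfrak A$.

The group $G$ is generated by its central identity component and a finite subgroup. By Jordan's theorem we may assume $G$ is commutative. Then $G=G_s\times G_u$ with $G_s$ diagonalisable and $G_u$ unipotent. The group $G_s$ lies in a Levi subgroup of $\mathfrak A$ and normalises one of its maximal tori $T$ \cite[II.5.16]{SS}. The Weyl group has bounded order, so we may assume $G_s\subseteq T$.

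If $H^0(-mK_F)^T\ne0$, then $G_u$ has a non-zero fixed vector in $H^0(-mK_F)^{G_s}$. So it is enough to find $T$-invariant sections. Note that $T$ acts on $F$, since it acts on the section ring of the transform on $F_0$ of an ample divisor $A$ on $F$.

\step2 We bound the weights. Linearise $A$, and give $K_F$ its natural linearisation. Let $\Pi_t$ be the polytope of normalised weights of sections of multiples of $-K_F+tA$. It is the convex hull of the normalised weights of semi-invariant local generators at the fixed points. So $\Pi_t$ converges to a polytope $\Pi_0$ as $t\to0$.

Up to conjugation, $T$ is the identity component of the stabiliser of a Hilbert point in the diagonal torus. There are finitely many such subtori. So for a suitable isomorphism $T\simeq\Gm^r$, the weight polytope of $H_0$ has bounded diameter. The divisor $(d+2)H_0+K_F-tA$ is big for small $t$. Multiplying by one of its semi-invariant plurisections shows that $\Pi_t$ has bounded diameter.

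We claim $0\in\Pi_0$. Let $\lambda$ be a one-parameter subgroup of $T$. On an equivariant log resolution, let $x_0=\lim_{s\to0}\lambda(s)x$ for general $x$. There are semi-invariant coordinates $z_j$ at $x_0$, adapted to the exceptional divisor, with weights $u_j\ge0$. A semi-invariant local generator of a Cartier multiple $lK_F$ pulls back to a unit times $\prod z_j^{la_j}(dz)^l$, where $a_j>-1$ since $F$ is klt. Its weight is $l\sum(a_j+1)u_j\ge0$. So $\lambda$ takes a non-positive value on $\Pi_0$. As $\lambda$ is arbitrary, the claim follows.

Thus there is a bounded $N\in\N$ with $\Pi_t\subseteq[-N,N]^r$ for all small $t$.

\step3 We construct the larger variety. Let $Z=(\PP^N)^{2r}$, and let $h$ be the sum of its hyperplane classes. Let $X\to Z$ be the $F$-bundle associated with the standard $(T\times T)$-torsor through $(a,b)\mapsto ab^{-1}$. A linearised divisor $E$ on $F$ defines a divisor $E_X$ on $X$, with
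$$H^0(E_X+kh)=\bigoplus_{u\in\Z^r}H^0(F,E)_u\otimes H^0\big(Z,\cO(u,-u)\otimes\cO(kh)\big).$$
Put $D=(-K_F)_X=-K_{X/Z}$. Then $H^0(mD)=H^0(-mK_F)^T$.

By Step 2, $D+tA_X+Nh$ is semi-ample for small $t$. So $-K_X=D+(N+1)h$ is nef. Also, $\Pi_t$ contains rational points of size $O(t)$, so $D+tA_X+O(t)h$ is $\Q$-effective. Hence $D$ is pseudo-effective.

The variety $X$ is $\epsilon$-lc, rationally connected and of bounded dimension. On a small $\Q$-factorialisation we have $D\in\F(X)$. Now apply Theorem \ref{t-face} with $B=0$ and $M=-K_X$.
\end{proof}

\section{\bf Proofs of main results}

\begin{proof}[Proof of Theorem \ref{t-main}]
We pass to a Galois cover which splits. Its degree is not bounded, so we need sections invariant under the Galois group. These come from Proposition \ref{p-inv}.

\step1 We construct the cover. By \cite[Theorem 1.5]{GKP2}, $X$ has a finite quasi-\'etale cover $X_1$ all of whose finite quasi-\'etale covers are \'etale. By the structure theorem of Matsumura and Wang \cite[Theorem 1.1]{MW}, a further quasi-\'etale cover is a locally constant fibration, with rationally connected fibre $F$, over a klt variety with numerically trivial canonical class.

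By \cite[Theorem 1.5]{HP} we may take the base to be $A\times Y$. Here $A=\C^q/\Lambda$ is abelian, $Y$ is canonical with $K_Y\sim0$, and all finite quasi-\'etale covers of $Y$ have irregularity zero. The monodromy preserves an ample class on $F$, so it lies in a linear group. Linear representations of $\pi_1(Y)$ have finite image \cite[Theorem I]{GGK}. So after covering $Y$ we obtain a quasi-\'etale cover of $X_1$ of the form
$$X'=X_A\times Y,\qquad X_A=(\C^q\times F)/\Lambda.$$

We can make $X'\to X$ Galois. Its Galois closure is \'etale over $X'$. As $F$ is simply connected, the closure corresponds to a subgroup $\Pi$ of finite index in $\Lambda\times\pi_1(Y)$. The image $\Lambda'$ of $\Pi$ in $\Lambda$ is the largest free abelian quotient of $\Pi$. So the preimage of $k\Lambda'$ is characteristic in $\Pi$. For sufficiently divisible $k$, it is the product of $k\Lambda'$ and a subgroup of $\pi_1(Y)$. The corresponding cover is Galois over $X$ and has the same form. Call it $X'$, and let $\Gamma$ be its Galois group.

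\step2 We show that $\Gamma$ acts diagonally. It acts on $A\times Y$, the base of the maximal rationally connected fibration. It preserves the Albanese map to $A$, and $\Aut(Y)$ is discrete, so this action is diagonal. Thus $\gamma(x,y)=(\gamma_y(x),\gamma(y))$ on $X'$. The map $y\mapsto\gamma_y$ goes from a projective variety of irregularity zero to a coset of the algebraic group $\Aut^0(X_A)$. Hence it is constant.

\step3 We construct the section. Translations of $\C^q$ act on $X_A$, so $\Aut^0(X_A)\to A$ is surjective. Its kernel is affine because $A$ is the Albanese variety. Let $\hat G$ be the largest anti-affine subgroup of $\Aut^0(X_A)$. It is commutative, is normalised by $\Gamma$, and surjects onto $A$, by the Rosenlicht decomposition \cite{Br}.

Let $\Gamma_1\subseteq\Gamma$ be the subgroup acting on $A$ by translations. By Minkowski's theorem its index is bounded in terms of $d$. For $\gamma\in\Gamma_1$, the commutator $g\mapsto\gamma g\gamma^{-1}g^{-1}$ maps the anti-affine group $\hat G$ to an affine group, so it is trivial.

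Let $G$ be the kernel of $\Gamma_1\hat G\to A$, where $\Gamma_1\hat G$ is taken inside $\Aut(X_A)$. Then $G$ is linear with central identity component, it acts on $F$, and $X_A=(\Gamma_1\hat G)\times^GF$. The fibre $F$ is $\epsilon$-lc with $-K_F$ nef. By Proposition \ref{p-inv}, $-mK_F$ has a non-zero $G$-invariant section for some $m=m(d,\epsilon)$. It extends to a $\Gamma_1\hat G$-invariant section of $-mK_{X_A}$.

By \ref{ss-quoted}(2), we may assume that $\Gamma$ acts trivially on $H^0(-mK_Y)$. We obtain a non-zero $\Gamma_1$-invariant section of $-mK_{X'}$. The product of its translates over $\Gamma/\Gamma_1$ is $\Gamma$-invariant and has bounded degree. It descends to $X$ because $X'\to X$ is quasi-\'etale. Taking a power makes its degree depend only on $d$ and $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
A projective klt variety is $\epsilon$-lc for some $\epsilon>0$, and a canonical one is $1$-lc. Apply Theorem \ref{t-main}.
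\end{proof}

\begin{proof}[Proof of Corollary \ref{c-pairs}]
On a small $\Q$-factorialisation, apply Theorem \ref{t-face} with $M=-(K_X+B)$ and $D=pM$.
\end{proof}

\begin{thebibliography}{LMPTX}
\bibitem[AI]{AI} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[BP]{BP} T. Bauer, T. Peternell, \emph{Nef reduction and anticanonical bundles}, Asian J. Math. 8 (2004).
\bibitem[B12]{B12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).
\bibitem[B19]{B19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019); arXiv:1603.05765.
\bibitem[B21]{B21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem[B23]{B23} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. M$^{\rm c}$Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
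\bibitem[BZ]{BZ} C. Birkar, D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES 123 (2016).
\bibitem[BGS]{BGS} S. Boissi\`ere, O. Gabber, O. Serman, \emph{Sur le produit de vari\'et\'es localement factorielles ou $\Q$-factorielles}, arXiv:1104.1861.
\bibitem[Br]{Br} M. Brion, \emph{Anti-affine algebraic groups}, J. Algebra 321 (2009).
\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[DHP]{DHP} J.-P. Demailly, C. Hacon, M. P\u aun, \emph{Extension theorems, non-vanishing and the existence of good minimal models}, Acta Math. 210 (2013).
\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[Fi]{Fi} S. Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa 21 (2020).
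\bibitem[Fl]{Fl} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984).
\bibitem[Go]{Go} Y. Gongyo, \emph{Remarks on the non-vanishing conjecture}, arXiv:1201.1128.
\bibitem[GGK]{GGK} D. Greb, H. Guenancia, S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).
\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[GKP1]{GKP1} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem[GKP2]{GKP2} D. Greb, S. Kebekus, T. Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. 165 (2016).
\bibitem[HP]{HP} A. H\"oring, T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).
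\bibitem[HLS]{HLS} Z. Hu, K. Liu, Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.
\bibitem[HK]{HK} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).
\bibitem[Jet]{Jets} \emph{Jet estimates and canonical non-vanishing -- A survey}, arXiv:2612.21064.
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer (2004).
\bibitem[LMPTX]{LMPTX} V. Lazi\'c, S. Matsumura, T. Peternell, N. Tsakanikas, Z. Xie, \emph{The Nonvanishing problem for varieties with nef anticanonical bundle}, arXiv:2202.13814.
\bibitem[Log]{LA} \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.
\bibitem[MW]{MW} S. Matsumura, J. Wang, \emph{Structure theorem for projective klt pairs with nef anti-canonical divisor}, arXiv:2105.14308.
\bibitem[M\"u]{Mu} N. M\"uller, \emph{Two nonvanishing results concerning the anti-canonical bundle}, preprint (2023).
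\bibitem[Na]{Na} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14 (2004).
\bibitem[O1]{O1} OpenAI, \emph{Log abundance in characteristic zero}, preprint (2026), github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint (2026), ibid.
\bibitem[O3]{O3} OpenAI, \emph{Bounded anticanonical metrics on klt pairs and torus quotients}, preprint (2026), ibid.
\bibitem[O4]{O4} OpenAI, \emph{Uniform pluricanonical Iitaka fibrations}, preprint (2026), ibid.
\bibitem[Ou]{Ou} W. Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. 304 (2023).
\bibitem[SS]{SS} T. A. Springer, R. Steinberg, \emph{Conjugacy classes}, Lecture Notes in Math. 131, Springer (1970).
\bibitem[Xu]{Xu} K. Xu, \emph{Picard ranks and Hodge numbers of Calabi-Yau varieties}, arXiv:2611.30618.
\end{thebibliography}
\end{document}
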